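\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Measures of positive entropy on subshifts associated with $\tilde A_2$ buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\G}{{\Gamma}}

\begin{document}

\begin{abstract}
Let $\G$ act freely and cocompactly on the vertices of a building of type $\tilde A_2$, or of any CAT(0) complex made of equilateral triangles. The flats, taken modulo $\G$, form a two dimensional subshift of finite type. We show that every ergodic measure of positive entropy is either the uniform measure of a periodic sub-building or is carried by the parallel set of a periodic wall. This analogue of the Einsiedler--Katok--Lindenstrauss theorem holds for exotic buildings, where no algebraic group is available. We also classify joinings, and deduce that the subshift of an $\tilde A_2$ group determines its triangle presentation, even up to measurable isomorphism.
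\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a locally finite, simply connected, two dimensional simplicial complex whose vertex links have no cycles of length less than six. When its triangles are made equilateral, $X$ is a CAT(0) space \cite{bh}, and we call it a \emph{triangle complex}. The main examples are the thick buildings of type $\tilde A_2$. By Tits' local criterion \cite[Theorem 4.9]{ro}, these are the triangle complexes whose links are incidence graphs of projective planes. The planes have a common order $q\ge2$, and the vertices have types in $\ZZ/3\ZZ$.

Throughout, $\G$ is a group of automorphisms of $X$ acting freely on the vertices, with finitely many orbits. If $X$ is a building, and $\G$ is type rotating and has one orbit, then $\G$ is an \emph{$\tilde A_2$ group}. Such groups are encoded by triangle presentations \cite{cmsz}.

Let $\bA$ be the plane tiled by equilateral triangles, with origin at a vertex. The vertices form a lattice $\Lambda\cong\ZZ^2$. The lines of the tiling, called \emph{walls}, are the integer level sets of six linear forms, called \emph{roots}. A \emph{flat} is a simplicial isometric embedding $f:\bA\to X$. The group $\G$ acts on flats by composition, and $\Lambda$ acts by the shifts $T_vf=f(\,\cdot+v)$. The set $\Omega$ of $\G$-orbits of flats is a subshift of finite type. When $X$ is a building and $\G$ is type rotating, the type rotating flats form a subshift $\Omega^+$. For an $\tilde A_2$ group this is the space of tiled apartments, which Robertson and Steger proved to be irreducible \cite{rs}.

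This article concerns the $\Lambda$-invariant probability measures $\mu$ on $\Omega$. Write $h_\mu(v)$ for the entropy of $T_v$. There are two natural sources of measures with positive entropy.

\begin{example}
A \emph{sub-building} of order $r$ and scale $e$ is a convex subcomplex $Z\subset X$ obtained from a thick $\tilde A_2$ building of order $r$ by cutting each chamber into $e^2$ triangles. The vertices of the original building are called \emph{thick}. Their types, up to a cyclic shift, are part of the data.

For a thick vertex $z$, consider the flats $f$ in $Z$ with $f(0)=z$ which are type rotating on $e\Lambda$. Let $\lambda_{Z,z}$ be the uniform law on them: all restrictions to a given finite convex subcomplex containing $0$ are equally likely. Call $Z$ \emph{periodic} if its stabilizer in $\G$ acts cocompactly on it. In that case $\sum_z\lambda_{Z,z}$ defines a finite measure on $\Omega$. Averaging over $\Lambda/e\Lambda$ and normalizing gives an invariant probability measure $\mu_Z$. If $X$ is a building then $\mu_X$ is the \emph{uniform measure} on $\Omega^+$.
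\end{example}

\begin{example}\label{slab}
A \emph{wall} of $X$ is a geodesic line $\ell$ made of edges. It is \emph{periodic} if some nontrivial element of $\G$ translates it. The union $P(\ell)$ of the lines parallel to $\ell$ is a convex subcomplex. It is isometric to $Y\times\RR$, where $Y$ is a tree whose vertices are the walls parallel to $\ell$ \cite[II.2.14]{bh}. Suppose that $\G$ contains $F\times\ZZ$, where $\ZZ$ acts trivially on $Y$ and $F$ is a nonabelian free group acting freely on $Y$. Then every ergodic measure on the reduced paths of the graph $F\backslash Y$ lifts to an ergodic measure on $\Omega$. Uncountably many of these have positive entropy.
\end{example}

If $\G$ is a lattice in $\mathrm{PGL}_3$ over a local field, then $\Omega^+$ is a factor of the action of the diagonal group on $\G\backslash\mathrm{PGL}_3$ \cite{mo}. For diagonal actions, the measures of positive entropy were classified by Einsiedler, Katok and Lindenstrauss on $\mathrm{SL}_n(\RR)/\mathrm{SL}_n(\ZZ)$ \cite{ekl}. This was extended to arithmetic quotients in characteristic zero \cite{el2}, and to lattices of inner type in positive characteristic \cite{elm}. Joinings were classified in characteristic zero in \cite{el1}, and in characteristic $p\ge5$ in \cite{elm}. Isomorphism rigidity for real groups goes back to \cite{ks}.

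These classifications first produce invariance under a unipotent subgroup, and then use Ratner's theorem or a substitute for it. That approach is not available for an exotic building, where $\G$ is not even linear \cite{bcl}. Our aim is to obtain the classification for the subshift of every triangle complex, using only the geometry of flats.

\begin{remark}
Two ideas come from elsewhere. Lemmas \ref{product}, \ref{net} and \ref{commutator} are combinatorial forms of the product lemma and the commutator argument of Einsiedler and Katok \cite{ek}. Proposition \ref{key} takes the place of the low entropy method. It uses almost invariant measures on pairs of nearby points, as do Burger's proof of relative property (T) \cite{bu} and the rigidity theorem of Ioana and Shalom \cite{is}.
\end{remark}

The main result is the following.

\begin{theorem}\label{main}
Let $X$ be a triangle complex, and let $\mu$ be an ergodic measure on $\Omega$ with $h_\mu(v)>0$ for some $v\in\Lambda$. Then one of the following holds.
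\begin{itemize}
\item[(A)] $\mu=\mu_Z$ for a periodic sub-building $Z$.
\item[(B)] There is a periodic wall $\ell$ such that almost every flat lies in a $\G$-translate of $P(\ell)$. In this case $\G$ contains $F_2\times\ZZ$.
\end{itemize}
\end{theorem}

The branching of flats in triangle complexes was studied by Barr\'e and Pichot \cite{bp}. The theorem shows that positive entropy of flats always has an algebraic cause.

\begin{corollary}\label{top}
Let $\Sigma\subset\Omega$ be closed and invariant, and let $v\in\Lambda$ not be parallel to a wall. If $T_v$ has positive topological entropy on $\Sigma$, then either $\G$ contains $F_2\times\ZZ$, or $\Sigma$ contains the support of $\mu_Z$ for a periodic sub-building $Z$.
\end{corollary}

For the next result, let $X_1,X_2$ be thick buildings with type rotating groups $\G_1,\G_2$ as above.

\begin{theorem}\label{join}
Let $\mu$ be an ergodic joining of $\mu_{X_1}$ and $\mu_{X_2}$. Then one of the following holds.
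\begin{itemize}
\item[(i)] $\mu$ is an ergodic component of $\mu_{X_1}\times\mu_{X_2}$. It is the whole product if one of the groups is transitive on types.
\item[(ii)] There are $t\in\Lambda$ and a type rotating isomorphism $\phi:X_1\to X_2$ such that $\G_0=\G_1\cap\phi^{-1}\G_2\phi$ has finite index in $\G_1$, and $\mu$ is the law of $(\G_1f,\G_2\phi T_tf)$ when $\G_0f$ is uniformly distributed.
\end{itemize}
\end{theorem}

\begin{corollary}\label{iso}
Every measurable isomorphism $(\Omega_1^+,\mu_{X_1})\to(\Omega_2^+,\mu_{X_2})$ commuting with the shifts has the form $\G_1f\mapsto\G_2\phi T_tf$, where $\phi\G_1\phi^{-1}=\G_2$. In particular, two $\tilde A_2$ groups have measurably isomorphic subshifts if and only if their triangle presentations are isomorphic.
\end{corollary}

Section 2 reduces Theorem \ref{main} to two cases, which are treated in Sections 3 and 4. Section 5 deals with joinings.

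\section{Reduction to two cases}

A \emph{basis} is a pair of roots $(\alpha,\beta)$ such that $\gamma=\alpha+\beta$ is a root. When a basis is fixed, points of $\bA$ are written in the coordinates $(\alpha,\beta)$, so that $\Lambda=\ZZ^2$. A \emph{sector} is a translate by $\Lambda$ of a set $\{\alpha\le0,\ \beta\le0\}$.

A convex subcomplex $K\subset\bA$ is defined by the inequalities $\delta\le c_\delta$, where $\delta$ runs over the roots and $c_\delta=\sup_K\delta\in\ZZ\cup\{\infty\}$. The \emph{hull} of a set is the smallest convex subcomplex containing it. Geodesics in $X$ are unique, so
\begin{equation}\label{hull}
\text{two flats which agree on a set containing an edge agree on its hull.}
\end{equation}

Suppose that $K$ contains an edge of the wall $\{\delta=k\}$, where $k=c_\delta$. Let $\Delta$ be the triangle on this edge outside $K$. The hull of $K\cup\Delta$ is obtained by raising $c_\delta$ by one. Thus, once $f|_K$ is known, $f(\Delta)$ determines the next strip of $f$ along the wall, whichever edge is used. We denote this finite piece of information by $s_\delta(k)$.

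Fix an ergodic measure $\mu$, and regard $f$ as a random flat. Since $\G$ acts freely on vertices, conditioning on the orbit of $f|_K$ amounts to fixing $f|_K$ and extending it at random. We then say ``given $f|_K$'', and call a value \emph{possible} if it has positive conditional probability. Assertions about $f$ are meant almost surely. The letters $H$ and $I$ denote entropy and mutual information. Put
$$h_\delta=H\bigl(s_\delta(0)\bigm| f|_{\delta\le0}\bigr),$$
and let $n_\delta(k)$ be the number of possible values of $s_\delta(k)$ given $f|_{\delta\le k}$.

Quantities such as $n_\delta(k)$ are unchanged by shifts along the wall. Their averages over $k$ are therefore $\Lambda$-invariant, and so are equal to their expectations. This will be used without further comment.

\begin{lemma}\label{product}
Let $K\subset\{\delta\le k\}$ contain a sector with one side in the wall $\{\delta=k\}$. Then $s_\delta(k)$ has the same law given $f|_K$ as given $f|_{\delta\le k}$.
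\end{lemma}

\begin{proof}
Let $S$ be the sector. Choose $v\in\Lambda$ along the wall so that the sectors $S_n=S+nv$ increase to the half-plane. The strip can be read off at any edge of the wall in $S_n$. By invariance, $H(s_\delta(k)\mid f|_{S_n})$ is therefore independent of $n$. By martingale convergence it equals $H(s_\delta(k)\mid f|_{\delta\le k})$. Hence $s_\delta(k)$ and $f|_{\delta\le k}$ are independent given $f|_S$.
\end{proof}

\begin{lemma}\label{formula}
For $v\in\Lambda$ we have $h_\mu(v)=\sum_\delta h_\delta\max(\delta(v),0)$. The same formula holds with all entropies conditioned on an invariant $\sigma$-algebra.
\end{lemma}

\begin{proof}
Let $K_R$ be the hexagon on which all roots are at most $R$. The orbits of $f|_{K_R}$ form an increasing, generating sequence of finite partitions. So $h_\mu(v)$ is the limit of the entropy of $f|_{K_R+v}$, given $f$ on all the sets $K_R-nv$ with $n\ge0$. For large $R$ these sets overlap, and by \eqref{hull} we may replace them by their hull
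$$\{\delta\le R\text{ whenever }\delta(v)\ge0\}.$$
Adding $K_R+v$ raises each of these bounds by $\delta(v)$. Do this one strip at a time. Each strip lies along a side whose length tends to infinity with $R$. Seen from the middle of that side, the known region converges to a half-plane. By martingale convergence the strip contributes $h_\delta+o(1)$.
\end{proof}

Fix a basis and put $S=\{\alpha\le0,\ \beta\le0\}$. The link of $f(0)$ contains the hexagon
$$f(0,-1),\quad m=f(1,-1),\quad y=f(1,0),\quad p=f(0,1),\quad x=f(-1,1),\quad f(-1,0).$$
Given $f|_S$, the vertices $m$ and $x$ record $s_\alpha(0)$ and $s_\beta(0)$. Let $M$ and $V$ be their sets of possible values. By Lemma \ref{product}, $\#M=n_\alpha(0)$ and $\#V=n_\beta(0)$. Given $f|_{\gamma\le0}$, either of $y$ and $p$ records $s_\gamma(0)$. Note that two distinct vertices of a link have at most one common neighbour.

\begin{lemma}\label{net}
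Given $f|_S$, the vertices $m$ and $x$ are independent. The laws of $y$ and $p$ given $f|_{\gamma\le0}$ are measures $A_m$ and $B_x$ which depend only on $f|_S$ and on $m$, respectively $x$. For every $(m,x)\in M\times V$, adjacency in the link is a measure preserving bijection from the support of $A_m$ to that of $B_x$.
\end{lemma}

\begin{proof}
The half-plane $\{\gamma\le0\}$ is the union of $S_1=\{\beta\le0,\ \gamma\le0\}$ and $S_2=\{\alpha\le0,\ \gamma\le0\}$. The set $S_1$ is built from $S$ by adding the strips $s_\alpha(0),s_\alpha(1),\dots$. By Lemma \ref{product}, the law of each of them is unchanged if we also condition on $f|_{S_2}$. Hence $f|_{S_1}$ and $f|_{S_2}$ are independent given $f|_S$.

By Lemma \ref{product} again, the law $A$ of $y$ given $f|_{\gamma\le0}$ is a function of $f|_{S_1}$, and the law $B$ of $p$ is a function of $f|_{S_2}$. Now $y$ is the common neighbour of $m$ and $p$, while $p$ is the common neighbour of $x$ and $y$. So adjacency is a measure preserving bijection between the supports, and $A$ is determined by $B$ and $m$. Fixing a typical value of $f|_{S_2}$, independence shows that $A$ depends only on $f|_S$ and $m$. The same argument applies to $B$.
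\end{proof}

\begin{lemma}\label{commutator}
If $n_\beta(k)\ge2$ then, given $f|_{\gamma\le j+k}$, each value of $s_\gamma(j+k)$ has probability at most $1/n_\alpha(j)$. In particular $n_\gamma(j+k)\ge n_\alpha(j)$.
\end{lemma}

\begin{proof}
We may take $j=k=0$. Choose $x'\ne x$ in $V$, and let $p$ be in the support of $B_x$. For each $m\in M$, Lemma \ref{net} gives a path $p,y_m,p'_m$ in the link, with $y_m$ adjacent to $m$, with $p'_m$ adjacent to $x'$, and with $B_{x'}(p'_m)=B_x(p)$.

The only common neighbour of $x$ and $x'$ is $f(-1,0)$, so $p'_m\ne p$. The only common neighbour of two elements of $M$ is $f(0,-1)$, so the $y_m$ are distinct. Since $y_m$ is the common neighbour of $p$ and $p'_m$, the $p'_m$ are distinct. Therefore $\#M\cdot B_x(p)\le1$.
\end{proof}

Let $\Phi=\{\delta:h_\delta>0\}$. By Lemma \ref{commutator}, if a basis lies in $\Phi$ then so does its sum. Since $h_\mu(v)=h_\mu(-v)$, Lemma \ref{formula} gives $\sum h_\delta\delta=0$. Hence, if $\Phi$ spans the plane, it contains either two opposite pairs or three roots with sum zero. In both cases it contains all the roots. So when $\mu$ has positive entropy, there are only two cases:
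\begin{itemize}
\item[] {\bf Case 1:} $\Phi=\{\alpha,-\alpha\}$ for some root $\alpha$.
\item[] {\bf Case 2:} $\Phi$ consists of all six roots.
\end{itemize}

\section{Proof of the theorem for one pair of roots}

Fix a basis $(\alpha,\beta)$. Let $w=f|_{\alpha=0}$, and let $w_R$ be the restriction of $f$ to the segment $J_R=\{\alpha=0,\ |\beta|\le R\}$. The following result is used in both cases and also for joinings.

\begin{proposition}\label{key}
Let $\nu$ be a probability measure on $\Omega$ invariant under $e\Lambda$. Let $f\mapsto Z_f$ be a measurable, $\G$-equivariant, $e\Lambda$-invariant choice of a convex subcomplex containing the image of $f$. Suppose that, with $R$ running through the multiples of $e$,
\begin{itemize}
\item[(i)] $Z_f$ is a function of $w$;
\item[(ii)] $I(Z_f;w_{R+e}\mid w_R)\to0$ as $R\to\infty$;
\item[(iii)] given $w$, the laws of $f|_{\alpha\ge0}$ and of $f|_{\alpha\le0}$ have no atoms.
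\end{itemize}
Let $Z'$ be drawn from the law of $Z_f$ given $w_R$, independently of $f$. Then the probability that $Z'$ contains the whole wall $w$ tends to $1$ as $R\to\infty$.
\end{proposition}

The idea is that, if $w$ leaves $Z'$, then the part of $f$ inside $Z'$ is bounded by a roof. By (iii) the peak of the roof is close to $w$. By (i) and (ii) its position is almost invariant under shifts. These conclusions are incompatible.

\begin{proof}
For a finite convex subcomplex $K$, let $Q_K$ be the law of the $\G$-orbit of $(f,Z')$ when $Z'$ is drawn from the law of $Z_f$ given $f|_K$. Write $J=J_R$ and $v=(e,0)$.

\smallskip
\noindent{\bf Step 1: almost invariance.} Let $K=\{0\le\alpha\le e,\ |\beta|\le R\}$, which contains $J$ and $J+v$. Let $D$ be the triangle with corners $(0,0)$, $(0,e)$, $(e,0)$. The hull of $J_{R+e}\cup D$ contains $K$. Using \eqref{hull} and (i), we get
$$I(Z_f;f|_K\mid w_R)\le I(Z_f;w_{R+e}\mid w_R)+H(f|_D\mid w_{R+e})-H(f|_D\mid w).$$
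The right side tends to $0$, by (ii) and martingale convergence. Pinsker's inequality gives
$$\|Q_J-Q_K\|_1\le\sqrt{2I(Z_f;f|_K\mid w_R)}\longrightarrow0.$$
The same argument on the other side of the wall, followed by a shift, gives $\|Q_{J+v}-Q_K\|_1\to0$. The map $(f,Z')\mapsto(T_vf,Z')$ carries $Q_{J+v}$ to $Q_J$. Hence $Q_J$ is asymptotically invariant under this map, in total variation.

\smallskip
\noindent{\bf Step 2: the peak is not near $w$.} The set $C=f^{-1}(Z')$ is a convex subcomplex containing $J$. Put $c_\delta=\sup_C\delta$. The half of $w$ on which $\beta\ge0$ leaves $Z'$ exactly on the event
$$\cE=\{\min(c_\beta,c_\gamma)<\infty\}.$$
On $\cE$ put $\kappa=c_\gamma-c_\beta\in\ZZ\cup\{\pm\infty\}$. Replacing $f$ by $T_vf$ preserves $\cE$ and lowers $\kappa$ by $e$. By Step 1, any fixed number of the disjoint events $\cE\cap\{\kappa=k+ie\}$, $i\in\ZZ$, have asymptotically equal probabilities. Therefore
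\begin{equation}\label{spread}
Q_J(\cE,\ |\kappa|<t)\longrightarrow0\qquad\text{for each fixed }t.
\end{equation}

\smallskip
\noindent{\bf Step 3: the peak is not far from $w$.} We claim that, for given $w$ and $Z'$, at most one value of $f|_{0\le\alpha\le t}$ is compatible with $\cE\cap\{\kappa\ge t\}$.

On this event $c_\beta<\infty$ and $c_\alpha\ge c_\gamma-c_\beta\ge t$. Hence the vertices $u_k=(k,c_\beta)$, for $0\le k\le t$, lie in $C$, while the vertices $u_k+(0,1)$ do not. The vertex $u_0$ marks the place where $w$ leaves $Z'$, so it is determined by $w$ and $Z'$.

Suppose that $f$ is known on $\{0\le\alpha\le k\}$, where $k<t$. The edge from $f(u_k)$ to $f(u_k+(0,1))$ is not in $Z'$. The vertex $f(u_{k+1})$ is in $Z'$ and forms a triangle with this edge. There is at most one such vertex. Indeed, the geodesic joining two of them would pass through the midpoint of the edge, and $Z'$ is a convex subcomplex. So $f(u_{k+1})$ is determined, and with it the strip $s_\alpha(k)$. This proves the claim.

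By symmetry, at most one value of $f|_{-t\le\alpha\le0}$ is compatible with $\cE\cap\{\kappa\le-t\}$. Under $Q_J$, the flat $f$ is independent of $Z'$ given $w$. Therefore $Q_J(\cE,\ |\kappa|\ge t)\le\eta_t$, where $\eta_t$ is the expected sum of the largest atoms of the laws of these two restrictions given $w$. The number $\eta_t$ does not depend on $R$, and it tends to $0$ by (iii).

Together with \eqref{spread}, this gives $Q_J(\cE)\to0$. The other half of $w$ is treated with the basis $(-\alpha,-\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in Case 1]
Apply the proposition with $\nu=\mu$, $e=1$ and $Z_f=P(w)$. Condition (i) is clear. By Lemma \ref{formula}, the shift along $w$ has entropy zero. So $H(w_{R+1}\mid w_R)\to0$, which gives (ii).

By the ergodic theorem, the probability of the first $t$ strips of $f|_{\alpha\ge0}$, given $f|_{\alpha\le0}$, is $\exp(-th_\alpha+o(t))$. So the law of $f|_{\alpha\ge0}$ has no atoms given $f|_{\alpha\le0}$, and hence none given $w$. The same holds for $-\alpha$. This gives (iii).

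Let $w'$ be an independent copy of $w$ given $w_R$. With probability tending to $1$, the wall $w$ lies in $P(w')$. A geodesic in $Y\times\RR$ which runs along a fibre for a positive length is that fibre. Hence $w=w'$ with probability tending to $1$.

It follows that the law of the orbit $\G w$ is purely atomic. This law is invariant under the shift along $w$, so each atom is a periodic wall. By ergodicity there is one periodic directed wall $\ell$ such that, modulo $\G$, almost every $w$ is parallel to $\ell$ and has the same direction.

It remains to find $F_2\times\ZZ$. Write $P(\ell)=Y\times\RR$. Let $G$ be the group of elements of $\G$ which carry $\ell$ to a parallel wall with the same direction. Almost every point of $\Omega$ determines a line in $Y$, up to the action of $G$. By (iii), any given end of $Y$ is almost never an end of this line.

Suppose that $G$ preserved a set of one or two points of $Y\cup\partial Y$. Projecting this set to the line would mark a nonempty finite set of walls $\{\alpha=k\}$, compatibly with the shifts. This contradicts Poincar\'e recurrence. A group acting on a tree with no such invariant set contains a free group $F$ of rank two acting freely \cite{pv}.

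Let $g\ne1$ translate $\ell$, and let $a$ be a generator of $F$. Since $Y$ is locally finite, some power $g^n$ preserves $a\ell$. The elements $g^n$ and $ag^na^{-1}$ translate $a\ell$ by the same amount, so they are equal. Thus $F$ commutes with a power of $g$. It meets $\langle g\rangle$ trivially, because $g$ fixes a vertex of $Y$. This proves (B).
\end{proof}

\section{Proof of the theorem for six roots}

Assume now that every $h_\delta$ is positive.

\begin{lemma}\label{thick}
There are integers $r\ge2$ and $e\ge1$, and a coset $u+e\Lambda$ depending on $f$, with the following property. Given $f|_{\delta\le k}$, the strip $s_\delta(k)$ is uniformly distributed over $r$ values if its wall meets the coset, and is determined otherwise. In particular $h_\delta=(\log r)/e$.
\end{lemma}

\begin{proof}
Let $D_\delta=\{k:n_\delta(k)\ge2\}$, a set of positive density. Let $N_\delta$ be the expectation of $\log n_\delta(0)$. Averaging the inequality of Lemma \ref{commutator} over $j$ gives $N_\gamma\ge N_\alpha$. Any two roots at an angle of $60^\circ$ can serve as $\alpha$ and $\gamma$, so all the $N_\delta$ are equal.

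The function $1_{\{n_\beta(0)\ge2\}}(\log n_\gamma(0)-\log n_\alpha(0))$ is nonnegative, and its ergodic averages along $(1,0)$ vanish. So it is zero. Thus
$$n_\gamma(j+k)=n_\alpha(j)\qquad(j\in\ZZ,\ k\in D_\beta),$$
and Lemma \ref{commutator} shows that all the strips are uniformly distributed.

Using also the basis $(\beta,\alpha)$, we get $D_\gamma=D_\alpha+k=D_\beta+j$ and $n_\alpha(j)=n_\beta(k)$ for $j\in D_\alpha$, $k\in D_\beta$. So the six sets $D_\delta$ are translates of one another, and each is invariant under its own differences. They are therefore cosets of one subgroup $e\ZZ$, and the functions $n_\delta$ take a single value $r$ on them. By ergodicity $e$ and $r$ are constant.

Finally, $D_\gamma=D_\alpha+D_\beta$ and $D_\alpha=D_\gamma+D_{-\beta}$, so $D_{-\beta}=-D_\beta$. Hence $D_\delta=\delta(u)+e\ZZ$ for some $u\in\Lambda$.
\end{proof}

Call a wall \emph{thick} if it meets this coset.

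\begin{lemma}\label{build}
For each sector $S$ with apex $0$ there is a sub-building $Z(f,S)$, of order $r$ and scale $e$, with the following properties.
\begin{itemize}
\item[(a)] It contains $f$ as a type rotating flat. It is $\G$-equivariant and shift invariant, and is determined by the restriction of $f$ to any translate of $S$.
\item[(b)] If $\{\delta\le k\}$ contains a translate of $S$ then, given $f|_{\delta\le k}$, the strip $s_\delta(k)$ is uniformly distributed over the strips of $Z(f,S)$ which extend $f|_{\delta\le k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a map $\sigma:S+u\to X$ \emph{accessible} if it is a possible value of $f|_{S+u}$ given $f$ on some smaller translate of $S$. There are countably many accessible maps, and each has positive conditional probability. So each of them has every almost sure property of $f|_{S+u}$. The family of accessible maps is determined by the restriction of $f$ to any translate of $S$. It is closed under restriction to smaller translates, and under possible extensions. Let $Z$ be the union of the images of these maps.

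Each vertex $z$ of $Z$ is the apex of exactly one accessible map $\sigma_z$. Indeed, two accessible maps with apex $z$ agree with $f$ on a common sector. The distances from $z$ to the points of this sector determine $u$. So the maps have the same domain, and they agree by \eqref{hull}.

It follows that the link of $z$ in $Z$ is the union $\Pi$ of the hexagons at $z$ which are possible given $\sigma_z$. Lemmas \ref{net} and \ref{thick} describe $\Pi$ according to the number of thick walls through $u$.
\begin{itemize}
\item If there are three, then $\#M=\#V=r$ and each $A_m$ and $B_x$ has $r$ atoms. So $\Pi$ is bipartite and $(r+1)$-regular, with $2(r^2+r+1)$ vertices and girth at least six. It is the incidence graph of a projective plane of order $r$.
\item If there is one, then $\Pi$ consists of $r+1$ paths of length three joining the two directions of that wall.
\item If there is none, then $\Pi$ is a hexagon.
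\end{itemize}
In each case $\Pi$ has angular diameter $\pi$. The link in $X$ has no loop shorter than $2\pi$, so $\Pi$ contains every geodesic of length less than $\pi$ between two of its points. Thus $Z$ is connected and locally convex. Hence it is convex and simply connected \cite[II.4.14]{bh}.

The coset of Lemma \ref{thick} is determined by $f$ on any translate of $S$, so it is the same for all accessible maps. The thick walls cut $\bA$ into triangles of side $e$. Since $Z$ branches only along the images of thick walls, the images of these triangles tile $Z$. The links of this coarser complex are projective planes of order $r$, and its vertices inherit types from $\bA$. By Tits' criterion it is a building.

Property (a) is now clear. The possible values of $s_\delta(k)$ in (b) lie in $Z$, and their number, $r$ or $1$, is the number of strips available in $Z$.
\end{proof}

The next result completes the proof of Theorem \ref{main}.

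\begin{proposition}\label{periodic}
Suppose that $h_\delta=(\log r)/e$ for all $\delta$, and that there are sub-buildings $Z(f,S)$ as in Lemma \ref{build}. Then $Z_f=Z(f,S)$ does not depend on $S$, and lies almost surely in the orbit of one periodic sub-building $Z$. Moreover $\mu=\mu_Z$.
\end{proposition}

\begin{proof}
{\bf Step 1: independence of $S$.} Let $S,S'$ be adjacent sectors, and put $Z=Z(f,S)$, $Z'=Z(f,S')$ and $W=S\cup S'$. The restriction $f|_{W+u}$ determines both $Z$ and $Z'$. The rest of $f$ is obtained by adding strips along the two sides of $W+u$. By (b), the support of the law of $f$ given $f|_{W+u}$ is the set of all flats in $Z$ extending $f|_{W+u}$. It is also the set of all such flats in $Z'$.

In the projective plane at infinity of $Z$, the sectors $f(S)$ and $f(S')$ define two adjacent flags. By duality we may take them to be $(P_1,L)$ and $(P_2,L)$. Each point $P\notin L$ spans an apartment with $P_1$ and $P_2$. This apartment contains $f(W+u)$ for some $u$, so it lies in $Z'$.

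Thus the boundary of the convex set $Z\cap Z'$ contains every point off $L$. This boundary contains the geodesic between any two of its points at distance less than $\pi$, so it is closed under joins and meets. It is therefore the whole boundary of $Z$. Every point of $Z$ lies on a ray from $f(0)$, so $Z\subset Z'$. By symmetry $Z=Z'$. In particular, $Z_f$ is determined by the restriction of $f$ to any half-plane.

\smallskip
\noindent{\bf Step 2: uniformity.} Let $\nu$ be $\mu$ conditioned on $f(0)$ being a thick vertex. Then $\nu$ is invariant under $e\Lambda$, and $\mu$ is the average of its translates. From now on we use $\nu$, and edges, chambers and strips are those of side $e$.

Given $Z_f=Z$ and $f(0)=z$, the law of $f$ is $\lambda_{Z,z}$. Indeed, by (b) and Step 1 each new strip is uniformly distributed in $Z$. So we need only consider the image of one chamber $\Delta$ at $0$. Let $\Delta'$ be an adjacent chamber at $0$, and let $c\ne c'$ be chambers of $Z$ on an edge at $z$ of the corresponding type. Then
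$$\tfrac1r\Pr(f\Delta=c)=\Pr(f\Delta=c,\ f\Delta'=c')=\tfrac1r\Pr(f\Delta'=c').$$
There are at least three chambers on the edge, so they are all equally likely to be $f\Delta$. The link of $z$ is connected, and the assertion follows.

\smallskip
\noindent{\bf Step 3: the hypotheses of Proposition \ref{key}.} Condition (iii) follows from Step 2.

The edges of $w$ form a stationary process modulo $\G$. By Lemma \ref{formula}, its entropy is at most $2\log r$. On the other hand, given $Z_f$ and a segment of $w$, the next edge in either direction is uniformly distributed over $r^2$ continuations. So the mutual information between $Z_f$ and the next edge, given the segment, tends to $0$ as the segment grows. This gives (ii).

In the limit, the next edge is independent of $Z_f$ given the preceding ray. Hence the set of $r^2$ continuations in $Z_f$ is a function of that ray. In the link they are the points off a line, and by convexity they generate the star of the vertex in $Z_f$. So the strips of $Z_f$ along $w$ are determined by $w$.

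Apply this to each of the walls $\{\alpha=ke\}$, $k\ge0$. It shows that the law of $f|_{\alpha\ge0}$, given $w$ and $Z_f$, depends only on $w$. Since $f|_{\alpha\ge0}$ determines $Z_f$, condition (i) follows.

\smallskip
\noindent{\bf Step 4: periodicity.} Take $R$ so large that $w\subset Z'$ with positive probability, where $Z'$ is as in Proposition \ref{key}. Given $w_R$, $Z_f$ and $Z'$, the wall $w$ is uniformly distributed over the extensions of $w_R$ in $Z_f$. On walls contained in $Z_f\cap Z'$, this law agrees with the corresponding law for $Z'$, because each new edge has probability $r^{-2}$ in both.

So, on the event $w\subset Z'$, the law of $(Z_f,w,Z')$ is symmetric in $Z_f$ and $Z'$. By (i), $Z_f=Z'$ on this event. These two are independent given $w_R$, so the law of $Z_f$ has an atom $Z$. By ergodicity, $Z_f\in\G Z$ almost surely.

Lift $\nu$ to a $\G$-invariant measure on flats, and let $\omega(z)$ be the mass of $\{Z_f=Z,\ f(0)=z\}$. Shift invariance and Step 2 give $\omega(z)=\omega(z')$ for adjacent thick vertices. So $\omega$ is a positive constant. Its sum over representatives of the orbits of the stabilizer of $Z$ is $1$. Hence $Z$ is periodic, and $\mu=\mu_Z$.
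\end{proof}

\begin{proof}[Proof of Corollary \ref{top}]
By \eqref{hull}, $T_v$ is expansive. Its measures of maximal entropy on $\Sigma$ therefore form a nonempty compact convex set. The abelian group $\Lambda$ preserves this set and so fixes a point of it. Apply Theorem \ref{main} to an ergodic component of positive entropy.
\end{proof}

\section{Proof of the classification of joinings}

Let $\mu$ be an ergodic joining, and let $q_i$ be the order of $X_i$. Regard a pair $f=(f_1,f_2)$ as a flat in $X_1\times X_2$, with vertices, strips and adjacency understood coordinatewise. The proofs of Lemmas \ref{product}, \ref{formula} and \ref{net} apply unchanged. So do those of Propositions \ref{key} and \ref{periodic}, with graphs of type rotating isomorphisms $\phi:X_1\to X_2$ in place of sub-buildings. Indeed such a graph is convex, and the set where $\phi f_1=f_2$ is a convex subcomplex of $\bA$.

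Write $s^i_\delta(k)$ for the strips of $f_i$. Let $\cH_\delta(j,k)$ be the $\sigma$-algebra generated by $f_1|_{\delta\le j}$ and $f_2|_{\delta\le k}$. Put
$$E_\delta(j)=H\bigl(s^2_\delta(0)\mid\cH_\delta(j,0)\bigr),\qquad E'_\delta(k)=H\bigl(s^1_\delta(0)\mid\cH_\delta(0,k)\bigr).$$
These are nonincreasing functions.

\begin{lemma}\label{far}
$E_\delta(-\infty)=\log q_2$ and $E'_\delta(-\infty)=\log q_1$.
\end{lemma}

\begin{proof}
For the pair $(T_tf_1,f_2)$, the entropy of the root $\delta$ is $E_\delta(j)+E'_\delta(1-j)$, where $j=\delta(t)$. Apply Lemma \ref{formula} with $t=-nv$, and let $n\to\infty$. This gives
$$h_\mu(v)=\sum_\delta\bigl(E_\delta(-\infty)+E'_\delta(\infty)\bigr)\max(\delta(v),0).$$
The Abramov--Rokhlin formula over the second factor, with the relative form of Lemma \ref{formula}, gives the same expression with $\log q_2$ in place of $E_\delta(-\infty)$. Since $E_\delta\le\log q_2$, the first assertion follows. The second is symmetric.
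\end{proof}

In particular, all $q_2$ values of $s^2_\delta(k)$ are possible given $\cH_\delta(j,k)$, once $j$ is sufficiently negative (depending on $f$).

\begin{lemma}\label{offset}
Suppose that $s^2_\alpha(k)$ has $N$ possible values given $\cH_\alpha(j,k)$, and that $s^2_\beta(k')$ has at least two given $\cH_\beta(j',k')$. Then each value of $s^2_\gamma(k+k')$ has probability at most $1/N$ given $\cH_\gamma(j+j',k+k')$.
\end{lemma}

\begin{proof}
Shift $f_1$ by $(j,j'-1)$ and $f_2$ by $(k,k')$, and apply Lemma \ref{net}. Besides $x=(x_1,x_2)$, the set $V$ contains some $x'=(x_1,x_2')$ with $x_2'\ne x_2$. The elements of $M$ have $N$ different second coordinates.

Let $p=(p_1,p_2)$ be an atom of $B_x$. The argument of Lemma \ref{commutator} gives $N$ distinct atoms of $B_{x'}$, each of mass $B_x(p)$. They all have first coordinate $p_1$, because $x_1$ is unchanged. For the same reason, $B_x$ and $B_{x'}$ have the same first marginal. Hence $B_x(p_2\mid p_1)\le1/N$.
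\end{proof}

\begin{proof}[Proof of Theorem \ref{join}]
Let $b_\delta(k)$ be the supremum of the integers $j$ for which $s^2_\delta(k)$ has at least two possible values given $\cH_\delta(k+j,k)$. Define $b'_\delta(k)$ in the same way with the factors exchanged. Lemma \ref{far} shows that these quantities are greater than $-\infty$. Lemma \ref{offset} gives
\begin{equation}\label{super}
b_\gamma(k+k')\ge b_\alpha(k)+b_\beta(k'),
\end{equation}
and likewise for $b'$.

\smallskip
\noindent{\bf Case 1:} one of these quantities is infinite with positive probability. By symmetry and ergodicity, we may assume that almost surely $b_\beta(k')=\infty$ for some $k'$. Apply Lemma \ref{offset} with $N=q_2$ and with $j'$ arbitrary. It shows that every $s^2_\gamma(k)$ is uniform given $\cH_\gamma(j,k)$, for all $j$. Thus $b_\gamma$ is infinite too, and we can repeat the argument all around the hexagon of roots.

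Hence every strip of $f_2$ is uniform, given the preceding half-plane and the whole of $f_1$. Apply the argument of Step 2 of Proposition \ref{periodic} across all three sides of a chamber. It shows that $f_2$ is uniformly distributed, given $f_1$ and the $\G_2$-orbit of the type of $f_2(0)$. So $\mu\le3\,\mu_{X_1}\times\mu_{X_2}$, and (i) follows.

\smallskip
\noindent{\bf Case 2:} they are all finite. The suprema $\bar b_\delta=\sup_kb_\delta(k)$ and $\bar b'_\delta=\sup_kb'_\delta(k)$ are constant, by ergodicity. They are also finite. Indeed, for large $c$ the sets $\{k:b_\alpha(k)\ge-c\}$ and $\{k:b_\gamma(k)\le c\}$ both have density greater than $1/2$. Then \eqref{super} gives $b_\beta(k')\le2c$ for every $k'$.

By \eqref{super}, $\bar b_\gamma\ge\bar b_\alpha+\bar b_\beta$. Using also the basis $(\gamma,-\beta)$, we get $\bar b_\beta+\bar b_{-\beta}\le0$. The same inequalities hold for $\bar b'$.

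We claim that $\bar b_\delta+\bar b'_\delta\ge0$. Otherwise, put $j=k+\bar b_\delta+1$. Then $\cH_\delta(j,k)$ determines $s^2_\delta(k)$, and $\cH_\delta(j,k+1)$ determines $s^1_\delta(j)$. By induction $\cH_\delta(j,k)$ determines $f$, for every $k$. So $E_\delta$ vanishes identically, contrary to Lemma \ref{far}.

These inequalities force $\bar b'_\delta=-\bar b_\delta=\bar b_{-\delta}$ and $\bar b_\gamma=\bar b_\alpha+\bar b_\beta$. Hence $\bar b_\delta=\delta(t)$ for some $t\in\Lambda$. After replacing $f_2$ by $T_{-t}f_2$, we may assume that $\bar b=\bar b'=0$.

Now $s^1_\delta(k)$ and $s^2_\delta(k)$ determine each other given $\cH_\delta(k,k)$. It follows that $\cH_\delta(j,0)=\cH_\delta(0,0)$ for $j\le0$. So $E_\delta(0)=\log q_2$, and similarly $E'_\delta(0)=\log q_1$. Therefore $q_1=q_2=q$ and $h_\delta=\log q$. Each pair of strips is uniformly distributed over the graph of a bijection.

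Consider the accessible pairs $(\sigma_1,\sigma_2)$ defined on translates of $S$, as in Lemma \ref{build}. To enlarge a sector by one step is to choose $m$ and then $y$, or $x$ and then $p$. By Lemmas \ref{product} and \ref{net}, each choice is uniform on the graph of a bijection. So every embedding $\sigma_1$ of a translate of $S$ which agrees with $f_1$ on a subsector has exactly one partner $\sigma_2$, and conversely.

Each vertex of $X_i$ is the apex of exactly one such $\sigma_i$, and each chamber lies in one. Matching the apexes therefore defines a type rotating isomorphism $\phi:X_1\to X_2$, with $\sigma_2=\phi\sigma_1$ for all accessible pairs. Its graph has properties (a) and (b) of Lemma \ref{build}. Proposition \ref{periodic} now gives (ii), since the stabilizer of the graph is $\{(g,\phi g\phi^{-1}):g\in\G_0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
First, the uniform measure of a building is ergodic. Indeed, by Lemma \ref{formula} almost every ergodic component has $h_\delta=\log q$ for all $\delta$. By Section 4 it is then the measure of a sub-building of order $q$ and scale $1$, which is the whole building.

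The graph of an isomorphism therefore carries an ergodic joining. This joining is singular to the product, so it is of type (ii). After a shift we may take $t=0$.

Let $g\in\G_1$. For almost every $f$, both $(f,\phi f)$ and $(f,\phi gf)$ represent points of the graph. So $\phi gf=g'\phi f$ for some $g'\in\G_2$. By Proposition \ref{periodic}, a typical pair of flats determines the isomorphism whose graph carries it. Hence $\phi g=g'\phi$. Thus $\phi\G_1\phi^{-1}\subset\G_2$, and equality follows by symmetry.

For $\tilde A_2$ groups, we may compose $\phi$ with an element of $\G_2$ so that it matches the base vertices. Conjugation by $\phi$ then matches the generators and the triangle relations. The converse is clear.
\end{proof}

\begin{remark}
Example \ref{slab} shows that alternative (B) of Theorem \ref{main} cannot be reduced to a countable list of measures. The methods of this article say nothing about measures for which every shift has entropy zero, since condition (iii) of Proposition \ref{key} was obtained from positive entropy.
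\end{remark}

\end{document}
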